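\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dreg}{D_{\rm reg}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}

\begin{document}

\title[Generic polynomial systems and free models]{The degree of regularity of\\ generic polynomial systems and free models}
\author{Claude}
\date{Autonomous unpublished manuscript}

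\begin{abstract}
The cost of treating an overdetermined polynomial system by linear algebra is governed by its degree of regularity. For $\alpha n$ generic forms of degree $d$ in $n$ variables, Bardet, Faug\`ere, Salvy and Yang computed its asymptotics under a hypothesis that amounts to Fr\"oberg's conjecture. We prove the leading term of their formula unconditionally in characteristic zero, for every $d\ge2$ and $\alpha>1$. For quadrics, the degree of regularity is $(\alpha-\frac12-\sqrt{\alpha(\alpha-1)}+o(1))n$. Below this threshold, we determine the Hilbert function to leading exponential order. The proof has a parallel in the theory of intrinsic freeness of random matrices. We replace scalar coefficients by large random tensors, and analyze the resulting free model by a Dyson equation. The degree of regularity is the point at which this equation loses its solution.
\end{abstract}

\maketitle

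\section{Introduction}

A generic system with more polynomial equations than unknowns has no solution. The standard way to verify this is to multiply the equations by all monomials up to some degree and to look for a contradiction by Gaussian elimination. How large this degree must be is a basic question in commutative algebra \cite{Fro85,FL17}. It is also the question behind the complexity estimates for Gr\"obner basis and linearization algorithms that are used in cryptography \cite{CKPS00,Die04,BFSY05}.

The expected answer is obtained by supposing that the products satisfy no linear relations except the obvious ones. This assumption has been difficult to justify. When the number of equations is proportional to the number of unknowns, it concerns the rank of a matrix of exponential size that depends on only polynomially many parameters. The aim of this paper is to prove that the expected answer is asymptotically correct in this regime.

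\subsection{The degree of regularity}

Fix $d\ge2$. Let $S=\CC[x_1,\ldots,x_n]$, let $f_1,\ldots,f_r$ be forms of degree $d$, and let $I=(f_1,\ldots,f_r)$. The dimension of $(S/I)_D$ takes its smallest value on a nonempty Zariski open set of systems. We denote this generic value by $h_D(n,r)$. For $r\ge n$, the \emph{degree of regularity} is
$$
\dreg(n,r):=\min\{D:h_D(n,r)=0\}.
$$
Fr\"oberg \cite{Fro85} conjectured that
\begin{equation}\label{eq:froberg}
\sum_{D\ge0}h_D(n,r)z^D\stackrel{?}{=}\bigg[\frac{(1-z^d)^r}{(1-z)^n}\bigg]_+,
\end{equation}
where the series is cut off at its first nonpositive coefficient. Systems that satisfy \eqref{eq:froberg} are called semi-regular. Bardet, Faug\`ere, Salvy and Yang \cite{BFSY05} located the cutoff for $r=\alpha n$ by the saddle point method. In the quadratic case, their result leads to the prediction
\begin{equation}\label{eq:bfsy}
\dreg(n,\alpha n)\stackrel{?}{=}\Big(\alpha-\tfrac12-\sqrt{\alpha(\alpha-1)}+o(1)\Big)n.
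\end{equation}

The conjecture \eqref{eq:froberg} is known for $n\le3$ \cite{Fro85,Ani86} and for $r\le n+1$ \cite{Sta80}. For arbitrary $r$, Hochster and Laksov \cite{HL87} proved it in degree $d+1$. Nenashev \cite{Nen17} covered many further cases in low degree, and Boij, Dannetun and Lundqvist \cite{BDL26} recently reached degree $2d-1$ for large $n$. None of these results reaches the regime of \eqref{eq:bfsy}, where both $r-n$ and $D$ are proportional to $n$.

The known cases do give upper bounds of the correct order. For $2n$ quadrics, the case $r=n+1$ gives $\dreg\le\frac n2+O(1)$. One can do better by splitting the variables into blocks of eight and imposing sixteen quadrics on each block. As $\dreg(8,16)=3$ by \cite{HL87}, this gives $\dreg\le\frac n4+O(1)$. The predicted value, however, is about $0.0858\,n$. Any loss in this constant enters the complexity estimates exponentially.

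\subsection{Free models}\label{sec:introfree}

Our approach has a parallel in random matrix theory. To study a Gaussian matrix $X=\sum_ig_iA_i$, Bandeira, Boedihardjo and van Handel \cite{BBvH23} replace the scalars $g_i$ by independent $N\times N$ random matrices. As $N\to\infty$ one obtains a free model $X_{\rm free}$, whose spectrum can be computed from a Dyson equation. Their principle of \emph{intrinsic freeness} states that in many situations this computation already gives the answer for $X$ itself.

We use a similar construction for polynomial systems. Starting from a system of fixed size, we replace each variable by $N$ variables, each equation by $N$ equations, and each coefficient by a tensor built from independent random permutations of $[N]$. Such permutations are asymptotically free \cite{Nic93}, which in our setting means that the system looks locally like a tree. On a tree we can derive a closed equation, and it will turn out to describe the generic system as well.

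The inequalities of \cite{BBvH23} require a parameter $v(X)$ to be small, which cannot happen when the dimension is exponential in the number of coefficients. Here the scalar and free models are compared by algebraic means. In one direction we use that the generic system specializes to the $N$-fold model, and in the other we use an elementary bound on the Hilbert series.

\subsection{Overview of main results}

The following special case of our results establishes \eqref{eq:bfsy}.

\begin{thm}\label{thm:intro}
Let $d=2$. If $r/n\to\alpha\in(1,\infty)$ as $n\to\infty$, then
$$
\frac{\dreg(n,r)}{n}\longrightarrow\alpha-\frac12-\sqrt{\alpha(\alpha-1)}.
$$
\end{thm}

The results of Section \ref{sec:main} go further in three ways.
\begin{enumerate}[$\bullet$]
\item They apply to forms of any fixed degree $d\ge2$.
\item They determine $h_D(n,r)$ up to a factor $e^{o(n)}$ below the threshold.
\item They give a lower bound on the number of independent derivatives of \emph{every} space of polynomial solutions of the equations $f_a(\partial)g=0$.
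\end{enumerate}

\subsection{Overview of the proofs}

\subsubsection{A Dyson equation}

Equip $S$ with the inner product for which $x_i^*=\partial_i$, and identify $S/I$ with $I^\perp$. Given $g\in I^\perp$ of degree $\delta n$, we ask how much of $x_ig$ survives projection onto $I^\perp$. The answer controls the growth of the Hilbert function. To bound it from above, we may subtract from $x_ig$ any element of $I$.

The natural choice is a combination of the forms $f_a$ that contain $x_i$. These involve further variables, which can be corrected in the same way, and so on. On a tree, corrections made in different branches commute with each other and with each other's adjoints. This allows us to compute the norm of the corrected vector exactly. After $l$ rounds we find that the Hilbert function grows by a factor at most $1/u_l+o(1)$ per degree, where
\begin{equation}\label{eq:dyson}
\frac{u_0}{1-u_0}=\delta,\qquad\quad
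\frac{u_{l+1}}{1-u_{l+1}}=\delta+d\alpha\,\frac{u_l^d}{1-u_l^d}.
\end{equation}
The iteration has a fixed point in $(0,1)$ precisely when $\delta$ does not exceed the constant predicted in \cite{BFSY05}.

\subsubsection{From slow growth to vanishing}

Above the threshold we have $u_l\to1$. This says only that the Hilbert function has essentially stopped growing, and its value could still be exponentially large. However, our bound holds for all subspaces of $I^\perp$ at once. We deduce from this that each additional generic form divides the dimension by an arbitrarily large constant. Thus $o(n)$ additional forms bring it to zero.

\begin{rem}
Several ingredients are adapted from other subjects. Recursions on trees are a standard tool in spectral theory \cite{ATA73}, and our model is a random lift in the sense of \cite{AL02}. The form of \eqref{eq:dyson} was suggested by the nonrigorous Schwinger--Dyson equations for random quantum systems \cite{SY93,GPS01}. A related link between common kernels and the zeros of a generating function appears in quantum satisfiability \cite{SMLM16}. Lemma \ref{lem:plunnecke} is a linear version of Pl\"unnecke's inequality, and its proof is that of Petridis \cite{Pet12}. Lemma \ref{lem:generic} iterates a classical observation on elements of maximal rank in a space of matrices, cf.\ \cite{Fla62}.
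\end{rem}

\subsection{Organization of this paper}

We state our results in Section \ref{sec:main} and illustrate them in Section \ref{sec:ex}. Section \ref{sec:prelim} collects some general tools. The free model is constructed and analyzed in Section \ref{sec:free}, and the proofs are completed in Sections \ref{sec:exp} and \ref{sec:final}. Section \ref{sec:disc} describes what remains open.

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$, and $S_D$ is the space of forms of degree $D$. For a subspace $Z\subseteq S_D$, we denote by $\partial^jZ\subseteq S_{D-j}$ the span of all partial derivatives of order $j$ of its elements, and $\partial Z:=\partial^1Z$. A property is \emph{generic} if it holds on a nonempty Zariski open set. Constants may always depend on $d$ and $\alpha$.

\section{Main results}\label{sec:main}

Throughout this section, $d\ge2$ and $\alpha\in(1,\infty)$ are fixed, and $r=r(n)$ satisfies $r/n\to\alpha$ as $n\to\infty$.

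\subsection{The degree of regularity}

For $0\le u<1$, define
$$
\beta(u):=\frac{u}{1-u},\qquad
\varphi_\alpha(u):=\beta(u)-d\alpha\,\beta(u^d),\qquad
\delta_*(\alpha):=\max_{0\le u<1}\varphi_\alpha(u).
$$
By Lemma \ref{lem:phi} below, $\varphi_\alpha$ increases strictly up to a point $u_*\in(0,1)$ and decreases thereafter.

\begin{thm}\label{thm:reg}
We have $\dreg(n,r)=(\delta_*(\alpha)+o(1))n$.
\end{thm}

As generic systems minimize the Hilbert function, the lower bound in this theorem applies to every system of $r$ forms of degree $d$.

\subsection{The Hilbert function}

For $0\le\delta\le\delta_*(\alpha)$, let $u(\delta)$ be the solution of $\varphi_\alpha(u)=\delta$ in $[0,u_*]$. With $u=u(\delta)$, set
\begin{equation}\label{eq:s}
s(\delta):=\alpha\log(1-u^d)-\log(1-u)-\delta\log u
=\int_0^\delta\log\frac1{u(y)}\,dy.
\end{equation}
The two expressions agree as they have the same derivative and tend to zero as $\delta\downarrow0$. The first is the saddle point exponent of the coefficients in \eqref{eq:froberg}.

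\begin{thm}\label{thm:hilb}
If $D/n\to\delta\in(0,\delta_*(\alpha))$, then
$$
h_D(n,r)=e^{ns(\delta)+o(n)}.
$$
\end{thm}

Theorems \ref{thm:reg} and \ref{thm:hilb} are proved in Section \ref{sec:final}.

\subsection{Expansion}

Both results rest on a property of the \emph{inverse system}
$$
\cK:=\{g\in S:f_a(\partial)g=0\text{ for all }a\in[r]\}.
$$
This graded space is closed under differentiation. It is the annihilator of $I$ under the pairing $(f,g)\mapsto(f(\partial)g)(0)$, so that $\dim\cK_D=\dim(S/I)_D$.

\begin{thm}\label{thm:exp}
Let $0<t<1$ and $\delta>\max_{0\le u\le t}\varphi_\alpha(u)$. For all sufficiently large $n$, a generic system of $r$ forms of degree $d$ satisfies
$$
\dim\partial Z\ge t\dim Z
$$
for every $D\ge\delta n$ and every subspace $Z\subseteq\cK_D$.
\end{thm}

Note that every $t<1$ is allowed once $\delta>\delta_*(\alpha)$. Theorem \ref{thm:exp} is proved in Section \ref{sec:exp}.

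\section{Examples}\label{sec:ex}

\subsection{Quadrics}

For $d=2$ we can write
$$
\varphi_\alpha(u)=\frac{\alpha u}{1+u}-\frac{(\alpha-1)u}{1-u}.
$$
The derivative vanishes when $\frac{1-u}{1+u}=(1-\frac1\alpha)^{1/2}$, which yields
$$
\delta_*(\alpha)=\tfrac12\big(\sqrt\alpha-\sqrt{\alpha-1}\big)^2=\alpha-\tfrac12-\sqrt{\alpha(\alpha-1)}.
$$
Thus Theorem \ref{thm:intro} follows from Theorem \ref{thm:reg}.

Since $I$ contains all monomials of degree $\dreg$, its reduced Gr\"obner basis for any monomial order lies in degrees at most $\dreg$. The basis can therefore be found by Gaussian elimination in these degrees. For $2n$ generic quadrics we have $\delta_*=\frac32-\sqrt2$, and the number of monomials involved is
$$
\binom{n+\dreg}{n}=2^{(c+o(1))n},\qquad c=0.4328\ldots
$$

\subsection{Nullstellensatz certificates}

Our results also determine the degree needed to refute a generic inhomogeneous system.

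\begin{cor}
Let $F_1,\ldots,F_r$ be generic polynomials of degree at most $d$ in $n$ variables, where $r/n\to\alpha\in(1,\infty)$. The least $D$ for which there is an identity $1=\sum_aG_aF_a$ with $\deg G_a\le D-d$ is $(\delta_*(\alpha)+o(1))n$.
\end{cor}

\begin{proof}
Homogenize with a variable $x_0$ to obtain generic forms $f=(f_a)$ in $n+1$ variables. The identity exists if and only if $x_0^D\in(f)$, which is the case for $D\ge\dreg(n+1,r)$.

Conversely, suppose that $x_0^D\in(f)$ for generic $f$. The set of pairs $(f,\ell)$ with $\ell$ a linear form and $\ell^D\in(f)$ is constructible and invariant under changes of coordinates. It is therefore dense, so it contains a nonempty open set. Thus for generic $f$ we have $\ell^D\in(f)$ for generic $\ell$. These powers span all forms of degree $D$, so $D\ge\dreg(n+1,r)$. Now apply Theorem \ref{thm:reg}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

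\subsection{The threshold}

\begin{lem}\label{lem:phi}
For $\alpha>1$ there is $u_*\in(0,1)$ such that $\varphi_\alpha'>0$ on $(0,u_*)$ and $\varphi_\alpha'<0$ on $(u_*,1)$. Moreover, $\delta_*$ is continuous on $(1,\infty)$.
\end{lem}

\begin{proof}
With $u=e^{-2y}$, we compute
$$
u\varphi_\alpha'(u)=\frac1{4\sinh^2y}-\frac{\alpha d^2}{4\sinh^2(dy)}.
$$
This has the sign of $\frac{\sinh(dy)}{d\sinh y}-\sqrt\alpha$, and the ratio increases strictly from $1$ to $\infty$ on $y>0$. This proves the first claim. The function $\delta_*$ is finite on $(1,\infty)$ and is a supremum of affine functions, so it is convex and hence continuous.
\end{proof}

\subsection{Inverse systems}

We give $S$ the inner product for which the monomials $x^m$ are orthogonal and $\|x^m\|^2=\prod_im_i!$. Then $x_i^*=\partial_i$. The \emph{number operators} $M_i:=x_i\partial_i$ act by $M_ix^m=m_ix^m$. If the forms $f_a$ have real coefficients, then $f_a^*=f_a(\partial)$ and $\cK=I^\perp$.

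Denote by $P_Z$ the orthogonal projection onto $Z\subseteq S_D$, where $D\ge1$. Euler's identity $\sum_iM_i=D$ on $S_D$ and the relation $\partial_iP_Z=P_{\partial Z}\partial_iP_Z$ give
\begin{equation}\label{eq:euler}
D\dim Z=\sum_{i=1}^n\|\partial_iP_Z\|_{\rm HS}^2=\sum_{i=1}^n\|P_Zx_iP_{\partial Z}\|_{\rm HS}^2.
\end{equation}
If we drop $P_Z$ on the right and use $\partial_ix_i=M_i+1$, we obtain for $Z=\cK_D$ the crude bound
\begin{equation}\label{eq:crude}
D\,h_D(n,r)\le(n+D-1)\,h_{D-1}(n,r).
\end{equation}

The subspaces with the fewest derivatives have a useful additional property. When $\cK_D\ne0$, define
$$
\theta_D:=\min_{0\ne Z\subseteq\cK_D}\frac{\dim\partial Z}{\dim Z}.
$$

\begin{lem}\label{lem:plunnecke}
If $Z$ attains the minimum in $\theta_D$, then
$$
\dim\partial^{j+1}Z\le\theta_D\dim\partial^jZ\quad\text{for all }j\ge0.
$$
In particular, $\theta_{D-1}\le\theta_D$ for $D\ge2$.
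\end{lem}

\begin{proof}
Let $Q_1,\ldots,Q_L$ be the partial derivatives of order $j$. Define $Y_0=0$ and
$$
Y_k=Y_{k-1}+Q_kZ,\qquad Z_k=\{g\in Z:Q_kg\in Y_{k-1}\}.
$$
Then $\dim Y_k-\dim Y_{k-1}=\dim Z-\dim Z_k$. As derivatives commute, we have $\partial Y_k=\partial Y_{k-1}+Q_k\partial Z$ and $Q_k\partial Z_k\subseteq\partial Y_{k-1}$. Therefore
$$
\dim\partial Y_k-\dim\partial Y_{k-1}\le\dim\partial Z-\dim\partial Z_k\le\theta_D(\dim Z-\dim Z_k)
$$
by the minimality of $Z$. Summing over $k$ proves the inequality, as $Y_L=\partial^jZ$. The last claim follows from the case $j=1$, as $0\ne\partial Z\subseteq\cK_{D-1}$.
\end{proof}

\subsection{Adding a generic form}

The next lemma shows that a generic equation leaves few solutions if those solutions have many derivatives.

\begin{lem}\label{lem:generic}
Let $W\subseteq S_D$ be any subspace. For generic $f\in S_d$, the space $Z=\{g\in W:f(\partial)g=0\}$ satisfies
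$$
\sum_{j\ge0}\dim\partial^{dj}Z\le\dim W.
$$
\end{lem}

\begin{proof}
Choose $f$ so that $f(\partial)|_W$ has the largest possible rank. Fix $h\in S_d$ and $g_0\in Z$. The rank of $(f-\lambda h)(\partial)|_W$ is constant for $\lambda$ near $0$. Hence there is an analytic curve $g(\lambda)=\sum_j\lambda^jg_j$ in $W$, starting at $g_0$, with $(f-\lambda h)(\partial)g(\lambda)=0$. Comparing coefficients gives $f(\partial)g_j=h(\partial)g_{j-1}$ for $j\ge1$. Since $f(\partial)$ and $h(\partial)$ commute,
$$
f(\partial)^jg_j=h(\partial)^jg_0,\qquad f(\partial)^{j+1}g_j=0.
$$
Let $W_j=\{g\in W:f(\partial)^jg=0\}$. The restriction of $f(\partial)^j$ to $W_{j+1}$ has kernel $W_j$, and we have shown that its image contains $h(\partial)^jZ$ for all $h\in S_d$. The powers $h^j$ span $S_{dj}$, as they include the $dj$-th powers of all linear forms. Thus $\dim W_{j+1}-\dim W_j\ge\dim\partial^{dj}Z$, and we conclude by summing over $j$.
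\end{proof}

\section{The free model}\label{sec:free}

\subsection{The basic construction}

In this section $\alpha>1$ is rational. Let $p,N$ be positive integers such that $q=\alpha p$ is an integer. We use $n=pN$ variables $x_{j,s}$ with $j\in[p]$, $s\in[N]$. Given permutations $\pi_{b,\mu,k}$ of $[N]$, we define $r=qN$ forms
\begin{equation}\label{eq:model}
f_{b,s}=\sum_{\mu\in[p]^d}\ \prod_{k=1}^dx_{\mu_k,\pi_{b,\mu,k}(s)},\qquad b\in[q],\ s\in[N].
\end{equation}

We encode this system by a multigraph whose vertices are the $r$ forms, the $rp^d$ terms $(b,s,\mu)$, and the $n$ variables. Each term is joined to its form and to each of its $d$ factors. An edge between a term and a variable is called a \emph{slot}. Every form has $K$ terms and every variable has $\Delta$ slots, where
$$
K=p^d,\qquad\Delta=d\alpha K.
$$
From now on we label variables by $i\in[n]$ and forms by $a\in[r]$. We write $\tau\in a$ if $\tau$ is a term of $a$, and $e\in\tau$ if $e$ is a slot of $\tau$. The variable, term and form of a slot $e$ are denoted $i(e)$, $\tau(e)$ and $a(e)$. The variable in the $k$th factor of $\tau$ is denoted $i(\tau,k)$.

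For $m\in\mathbb{Z}_{\ge0}^n$, let $\bar m=\frac1n\sum_im_i$ and
$$
\nu_e(m):=\prod_{e'\in\tau(e),\,e'\ne e}m_{i(e')},\qquad
\nu_e^-(m):=\prod_{e'\in\tau(e),\,e'\ne e}(m_{i(e')}-1).
$$
We need the graph to be locally a tree, and local averages to be close to global ones.

\begin{defn}\label{defn:good}
Let $0<\eta<1$. The system \eqref{eq:model} is \emph{$\eta$-good} if $p\ge1/\eta$ and the following hold.
\begin{enumerate}[a.]
\item For all but $\eta n$ variables $i$, the nonbacktracking paths of length at most $1/\eta$ that start at $i$ have distinct endpoints.
\item For all $m\in\{0,\ldots,\lfloor1/\eta\rfloor\}^n$ and all $J\subseteq[d]$,
\begin{align}
\label{eq:mix1}
\frac1n\sum_{i=1}^n\bigg|\frac1\Delta\sum_{e:\,i(e)=i}\nu_e(m)-\bar m^{d-1}\bigg|&\le\eta,\\
\label{eq:mix2}
\frac1r\sum_{a=1}^r\bigg|\frac1K\sum_{\tau\in a}\prod_{k\in J}m_{i(\tau,k)}-\bar m^{|J|}\bigg|&\le\eta.
\end{align}
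\end{enumerate}
\end{defn}

\begin{lem}\label{lem:good}
For every $\eta$ there is $p$ such that an $\eta$-good system exists for all sufficiently large $N$.
\end{lem}

\begin{proof}
Choose the permutations independently and uniformly. Fix $m$, $J$ and signs $\varepsilon_i,\varepsilon_a'\in\{-1,1\}$, and consider
$$
X=\sum_e\varepsilon_{i(e)}\nu_e(m),\qquad
X'=\sum_a\varepsilon_a'\sum_{\tau\in a}\prod_{k\in J}m_{i(\tau,k)}.
$$
The factors of a term are determined by independent permutations, and $\mu$ ranges over all of $[p]^d$. Therefore
$$
\EE X=\Delta\bar m^{d-1}\sum_i\varepsilon_i,\qquad
\EE X'=K\bar m^{|J|}\sum_a\varepsilon'_a.
$$
Composing one permutation with a transposition changes $X$ and $X'$ by at most $C=4d\eta^{-d}$. Revealing the $drK$ values of the permutations one at a time and applying Azuma's inequality, as in \cite{Mau79}, gives
$$
\PP[|X-\EE X|>\lambda]\le2e^{-\lambda^2/(2C^2drK)},
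$$
and likewise for $X'$. We take $\lambda=\eta n\Delta$ for $X$ and $\lambda=\eta rK$ for $X'$. Both probabilities are then at most $2e^{-c_\eta Kn}$, where $c_\eta>0$ does not depend on $p,N$. There are at most $e^{C_\eta n}$ choices of $m,J,\varepsilon,\varepsilon'$. So if $p\ge1/\eta$ is fixed large enough, property b holds with probability $1-o(1)$ as $N\to\infty$.

Now explore the graph to distance $1/\eta$ from a given variable, revealing the permutations as needed. This takes a number of steps that is bounded independently of $N$. Each newly revealed slot leads to a vertex that was seen before with probability $O(1/N)$, and the same bound holds for leading to a term of a form that was seen before. Thus the expected number of variables that violate property a is $O(1)$, and Markov's inequality completes the proof.
\end{proof}

\subsection{An exact recursion}

Fix real numbers $c_0,c_1,\ldots$ to be chosen later. Write $e'\sim e$ if $e'\ne e$ and $i(e')=i(e)$. For every slot $e$, we define polynomials in $m$ by $C_e^0:=1$ and
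\begin{align}
\label{eq:R}
R_e^l&:=\sum_{\tau\in a(e),\,\tau\ne\tau(e)}
\bigg\{\prod_{e'\in\tau}\big(m_{i(e')}+C_{e'}^l\big)-\prod_{e'\in\tau}m_{i(e')}\bigg\},\\
\label{eq:C}
C_e^{l+1}&:=\bigg(1-c_l\sum_{e'\sim e}\nu_{e'}\bigg)^2
+c_l^2\sum_{e'\sim e}\nu_{e'}\big\{m_{i(e)}(\nu_{e'}-\nu_{e'}^-)+R_{e'}^l\big\}.
\end{align}
Note that $0\le\nu_e(\nu_e-\nu_e^-)\le\nu_e^2$ on $\mathbb{Z}_{\ge0}^n$. In particular, $C_e^l$ and $R_e^l$ are nonnegative there. We regard a polynomial in $m$ also as an operator on $S$ by substituting $M_i$ for $m_i$.

The following estimate is the heart of the proof. Here $\Pi$ denotes the orthogonal projection onto $\cK=I^\perp$.

\begin{prop}\label{prop:tree}
Suppose that the nonbacktracking paths of length at most $4l$ that start at the variable $i$ have distinct endpoints. Then
$$
\|\Pi x_ig\|^2\le\langle g,(M_i+C_e^l)g\rangle
$$
for every $g\in\cK$ and every slot $e$ with $i(e)=i$.
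\end{prop}

To prove it, we calculate modulo operators that cannot be detected on $\cK$. For a set of variables $U$, let $\cW_U$ be the algebra generated by $x_j,\partial_j$ with $j\in U$. Define the right ideal
$$
\cI_U:=\sum_{a:\,f_a\in\cW_U}f_a\cW_U.
$$
Its adjoint $\cI_U^*$ is a left ideal. We write $A\simeq_UB$ if $A-B\in\cI_U+\cI_U^*$. This relation has two properties that we will use.
\begin{enumerate}[$\bullet$]
\item If $A\simeq_UB$, then $\langle g,Ag\rangle=\langle g,Bg\rangle$ for all $g\in\cK$, as $f_a^*g=0$.
\item Let $U,U'$ be disjoint, $A,B\in\cW_U$ and $A',B'\in\cW_{U'}$. If $A\simeq_UB$ and $A'\simeq_{U'}B'$, then $AA'\simeq_{U\cup U'}BB'$, as $\cW_U$ and $\cW_{U'}$ commute.
\end{enumerate}
By the \emph{$l$-branch} of a slot $e$ we mean the collection of nonbacktracking paths of length at most $4l$ from $i(e)$ that do not begin with $e$.

\begin{lem}\label{lem:T}
Suppose that the paths in the $l$-branch of $e$ have distinct endpoints. Let $U$ be the set of variables among these endpoints, and let $i=i(e)$. Then there is $T_e^l\in\cW_U$ such that
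$$
T_e^l-x_i\in\cI_U,\qquad
T_e^l(T_e^l)^*\simeq_UM_i,\qquad
(T_e^l)^*T_e^l\simeq_UM_i+C_e^l.
$$
\end{lem}

\begin{proof}
The second relation follows from the first: if $T=x_i+J$ with $J\in\cI_U$, then $TT^*=M_i+x_iJ^*+JT^*$. We prove the other two by induction. For $l=0$ we take $T_e^0=x_i$.

Suppose that the lemma holds for $l$ and that $e$ satisfies the hypothesis for $l+1$. In this proof we use $b$ to denote the slots $b\sim e$, and we write $c=c_l$ and $\simeq$ for $\simeq_U$. The term $\tau(b)$ equals $x_iw_b$ for a monomial $w_b$. Define
$$
G_b:=\sum_{\tau\in a(b),\,\tau\ne\tau(b)}T_\tau,\qquad
T_\tau:=\prod_{e'\in\tau}T_{e'}^l,\qquad
F_b:=x_iw_b+G_b.
$$
By hypothesis, each $w_b$ is squarefree. Moreover, $x_i$, the monomials $w_b$, and all operators $T_{e'}^l$ that appear here involve pairwise disjoint sets of variables. Expanding the products $T_\tau$ shows that $F_b-f_{a(b)}\in\cI_U$, so $F_b\in\cI_U$. Thus
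$$
T:=x_i-c\sum_bF_bw_b^*
$$
satisfies $T-x_i\in\cI_U$. We take $T_e^{l+1}=T$, and it remains to compute
\begin{equation}\label{eq:TT}
T^*T=M_i+1-c\sum_b\big(w_bF_b^*x_i+\partial_iF_bw_b^*\big)+c^2\sum_{b,b'}w_bF_b^*F_{b'}w_{b'}^*.
\end{equation}

Since $[F_b^*,x_i]=w_b^*$ and $w_bw_b^*=\nu_b$, we have
$$
w_bF_b^*x_i=\nu_b+w_bx_iF_b^*\simeq\nu_b.
$$
The adjoint of this term is then also equivalent to $\nu_b$.

For the last sum in \eqref{eq:TT}, note that $F_b^*$ commutes with $w_{b'}^*$. Hence $w_bF_{b'}F_b^*w_{b'}^*\in\cI_U^*$, and we may replace $F_b^*F_{b'}$ by the commutator $[F_b^*,F_{b'}]$. If $b\ne b'$, this commutator equals $w_b^*w_{b'}$, so that
$$
w_bF_b^*F_{b'}w_{b'}^*\simeq\nu_b\nu_{b'}.
$$
If $b=b'$, we have instead
$$
[F_b^*,F_b]=(M_i+1)w_b^*w_b-M_iw_bw_b^*+[G_b^*,G_b].
$$
By disjointness and the induction hypothesis,
$$
[G_b^*,G_b]=\sum_{\tau\in a(b),\,\tau\ne\tau(b)}(T_\tau^*T_\tau-T_\tau T_\tau^*)\simeq R_b^l,
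$$
where this relation involves neither $x_i$ nor the variables of $w_b$. Using also that $w_b^2(w_b^*)^2=\nu_b\nu_b^-$, we obtain
$$
w_bF_b^*F_bw_b^*\simeq\nu_b^2+\nu_b\{M_i(\nu_b-\nu_b^-)+R_b^l\}.
$$
Substituting these expressions in \eqref{eq:TT} yields $T^*T\simeq M_i+C_e^{l+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
By Lemma \ref{lem:T} we have $T_e^lg-x_ig\in I$. Therefore
\[
\|\Pi x_ig\|^2=\|\Pi T_e^lg\|^2\le\|T_e^lg\|^2=\langle g,(M_i+C_e^l)g\rangle.\qedhere
\]
\end{proof}

\section{Expansion}\label{sec:exp}

\subsection{The Dyson equation}

We now average Proposition \ref{prop:tree} over the variables. For a good system, the recursion \eqref{eq:R}--\eqref{eq:C} then reduces to the scalar recursion \eqref{eq:dyson}.

\begin{prop}\label{prop:exp}
Let $\alpha>1$ be rational, $0<t<1$, and $\delta>\max_{[0,t]}\varphi_\alpha$. There is $\eta>0$ such that every $\eta$-good system satisfies $\dim\partial Z\ge t\dim Z$ for all $Z\subseteq\cK_{\lceil\delta n\rceil}$.
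\end{prop}

\begin{proof}
Suppose the conclusion fails. Then there is a sequence of $\eta$-good systems with $\eta\to0$ such that $\theta_D<t$, where $D=\lceil\delta n\rceil$. All limits below are taken along this sequence. In particular, $n,K,\Delta\to\infty$. Let $Z$ attain the minimum in $\theta_D$, and let $Y=\partial Z$.

\smallskip
\emph{Step 1: the law of the exponents.}
Let $m$ be the random vector in $\mathbb{Z}_{\ge0}^n$ whose law is defined by
$$
\EE[\Phi(m)]=\frac{\tr[P_Y\Phi(M_1,\ldots,M_n)]}{\dim Y}.
$$
Then $\bar m=(D-1)/n\to\delta$. The projection $1_{M_i\ge j}$ has the same kernel as $\partial_i^j$. Thus $P_Y1_{M_i\ge j}P_Y$ is a positive contraction of rank $\dim\partial_i^jY$, and Lemma \ref{lem:plunnecke} gives
\begin{equation}\label{eq:tail}
\PP[m_i\ge j]\le\frac{\dim\partial^{j+1}Z}{\dim\partial Z}\le t^j\qquad\text{for all }i,j.
\end{equation}
So all moments of $m_i$ are bounded uniformly. If we replace each $m_i$ by $\min(m_i,\lfloor1/\eta\rfloor)$, then by \eqref{eq:tail} and H\"older's inequality any product of at most $d$ coordinates changes by $o(1)$ in $L^1$, uniformly in the coordinates. It follows that the left-hand sides of \eqref{eq:mix1} and \eqref{eq:mix2}, evaluated at the random vector $m$, have expectation $o(1)$.

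\smallskip
\emph{Step 2: choice of coefficients.}
Define $u_l\in(0,1)$ by \eqref{eq:dyson}, and set
$$
z_l:=\frac{\delta}{\beta(u_l)},\qquad
\rho_l:=(\delta+z_l)^d-\delta^d.
$$
Then $z_0=1$, $\delta+z_l=\delta/u_l$, and $\rho_l=\delta^d/\beta(u_l^d)$. Thus \eqref{eq:dyson} can be written as
\begin{equation}\label{eq:z}
z_{l+1}=\frac{\rho_l}{\rho_l+d\alpha\delta^{d-1}}
=\min_{\gamma\in\mathbb{R}}\Big\{(1-\gamma\delta^{d-1})^2+\frac{\gamma^2\delta^{d-1}\rho_l}{d\alpha}\Big\}.
\end{equation}
Let $\gamma_l$ be the minimizer, and choose $c_l=\gamma_l/\Delta$ in \eqref{eq:C}.

\smallskip
\emph{Step 3: convergence of the recursion.}
Let $e$ be a uniformly distributed slot, independent of $m$. We claim that for each fixed $l$,
\begin{equation}\label{eq:conv}
C_e^l(m)\to z_l\quad\text{in }L^k\text{ for every }k<\infty.
\end{equation}
The sums in \eqref{eq:R} and \eqref{eq:C} have fewer than $K$ and $\Delta$ terms, respectively. By induction, \eqref{eq:tail} and the inequalities of H\"older and Minkowski show that $C_e^l$ and $R_e^l/K$ are bounded in every $L^k$. It therefore suffices to prove convergence in probability.

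The case $l=0$ is trivial. Suppose that \eqref{eq:conv} holds for $l$. A uniformly chosen slot of $a(e)$ outside $\tau(e)$ is itself uniformly distributed. So by H\"older's inequality, replacing each $C_{e'}^l$ by $z_l$ in \eqref{eq:R} changes $R_e^l/K$ by $o(1)$ in $L^1$. Restoring the missing term $\tau(e)$ changes it by $O(1/K)$. Expanding the products and applying \eqref{eq:mix2} through Step 1 now gives $R_e^l/K\to\rho_l$.

Similarly, a uniformly chosen $e'\sim e$ is uniformly distributed. Applying \eqref{eq:mix1} through Step 1, we obtain
$$
\frac1\Delta\sum_{e'\sim e}\nu_{e'}\to\delta^{d-1},\qquad
\frac1{\Delta^2}\sum_{e'\sim e}\nu_{e'}R_{e'}^l
=\frac1{d\alpha\Delta}\sum_{e'\sim e}\nu_{e'}\frac{R_{e'}^l}{K}\to\frac{\delta^{d-1}\rho_l}{d\alpha}.
$$
The terms of \eqref{eq:C} that contain $m_{i(e)}(\nu_{e'}-\nu_{e'}^-)$ contribute $O(1/\Delta)$ in $L^1$. Comparing with \eqref{eq:z} proves \eqref{eq:conv} for $l+1$.

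\smallskip
\emph{Step 4: conclusion.}
Fix $l$. As $Z\subseteq\cK$, identity \eqref{eq:euler} implies
$$
\frac Dt<\frac{D\dim Z}{\dim Y}\le\sum_{i=1}^n\frac{\|\Pi x_iP_Y\|_{\rm HS}^2}{\dim Y}.
$$
Once $4l\le1/\eta$, Proposition \ref{prop:tree} applies to all but $\eta n$ variables. For these, we sum it over an orthonormal basis of $Y\subseteq\cK$ and average over the slots at $i$. For the others we use $\|\Pi x_ig\|^2\le\langle g,(M_i+1)g\rangle$. Since $C_e^l\ge0$, this yields
$$
\frac Dt\le D-1+n\,\EE[C_e^l(m)]+\eta n.
$$
Dividing by $n$ and using \eqref{eq:conv} gives $\delta/t\le\delta+z_l=\delta/u_l$. Thus $u_l\le t$ for all $l$. But then \eqref{eq:dyson} implies
$$
\beta(u_{l+1})-\beta(u_l)=\delta-\varphi_\alpha(u_l)\ge\delta-\max_{[0,t]}\varphi_\alpha>0
$$
for all $l$, which contradicts $\beta(u_l)\le\beta(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}

It remains to pass from the model \eqref{eq:model} to generic systems.

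\begin{proof}[Proof of Theorem \ref{thm:exp}]
Choose a rational $\alpha'\in(1,\alpha)$ and $\delta'<\delta$ such that $\delta'>\max_{[0,t]}\varphi_{\alpha'}$. Apply Proposition \ref{prop:exp} and Lemma \ref{lem:good} with these parameters and $N=\lceil n/p\rceil$. For large $n$, we obtain $r'\le r$ forms in $n'\ge n$ variables, with $\delta'n'\le\delta n$. By Lemma \ref{lem:plunnecke}, this system has the required expansion in all degrees $D\ge\delta'n'$.

Set the last $n'-n$ variables equal to zero, and append $r-r'$ arbitrary forms. The new inverse system is contained in the old one. We have therefore found one system of $r$ forms in $n$ variables for which the conclusion holds in degree $D=\lceil\delta n\rceil$.

For each $k$, consider the pairs $(f,Z)\in S_d^r\times\mathrm{Gr}(k,S_D)$ such that $f_a(\partial)Z=0$ for all $a$ and $\dim\partial Z<tk$. This set is Zariski closed. As Grassmannians are projective, its image in $S_d^r$ is closed as well. The complement of the union of these finitely many images is open, and we have just shown that it is nonempty. Thus the conclusion holds generically in degree $\lceil\delta n\rceil$. It extends to all higher degrees by Lemma \ref{lem:plunnecke}.
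\end{proof}

\section{The degree of regularity and the Hilbert function}\label{sec:final}

In this section $r/n\to\alpha>1$, and we write $h_k=h_k(n,r)$ and $\delta_*=\delta_*(\alpha)$.

\subsection{Upper bounds}

\begin{lem}\label{lem:vanish}
We have $\dreg(n,r)\le(\delta_*+o(1))n$.
\end{lem}

\begin{proof}
Fix $\delta>\delta'>\delta_*$ and let $D=\lceil\delta n\rceil$. By Lemma \ref{lem:phi}, there is $\alpha'\in(1,\alpha)$ with $\delta_*(\alpha')<\delta'$. Let $r'=\lfloor\alpha'n\rfloor$. Choose $L$ so large that $L^{\alpha-\alpha'}>2^{1+\delta}$. Then choose $t<1$ and an integer $J$ such that $\sum_{j=0}^Jt^{dj}\ge L$.

By Theorem \ref{thm:exp}, for large $n$ there are $r'$ forms whose inverse system $\cK$ satisfies $\dim\partial Z\ge t\dim Z$ in all degrees at least $\delta'n$. As $D-dJ\ge\delta'n$ for large $n$, every subspace $Z\subseteq\cK_D$ satisfies
$$
\sum_{j=0}^J\dim\partial^{dj}Z\ge L\dim Z.
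$$
Starting from $W=\cK_D$, we now impose $r-r'$ further equations one at a time, choosing each by Lemma \ref{lem:generic}. Each divides the dimension of the solution space by at least $L$. Thus
$$
h_D\le L^{-(r-r')}\dim S_D\le L^{-(r-r')}2^{n+D}<1
$$
for large $n$, so that $h_D=0$.
\end{proof}

We extend the function \eqref{eq:s} by setting $s(\delta)=s(\delta_*)$ for $\delta>\delta_*$.

\begin{lem}\label{lem:upper}
We have $h_k\le e^{ns(k/n)+o(n)}$, uniformly in $k$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:vanish}, we need only consider $k\le(\delta_*+o(1))n$. Fix an integer $L\ge2$, and for $j\in[L]$ let $\delta_j=j\delta_*/L$ and $t_j=(1-\frac1L)u(\delta_j)$. By Lemma \ref{lem:phi} we have $\delta_j>\max_{[0,t_j]}\varphi_\alpha$. Theorem \ref{thm:exp} with $Z=\cK_k$ therefore gives, for large $n$,
$$
h_k\le h_{k-1}/t_j\qquad\text{whenever }k\ge\delta_jn.
$$
For $k<\delta_1n$ we use $h_k\le\binom{n+k}{k}\le e^{\varepsilon_Ln}$, where $\varepsilon_L\to0$ as $L\to\infty$.

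We multiply these inequalities, using at each degree the largest available $j$. As $\log(1/u(y))$ is positive and decreasing, the resulting Riemann sum is bounded by the integral in \eqref{eq:s}. This gives
$$
\frac1n\log h_k\le s(k/n)+\varepsilon_L-\delta_*\log(1-\tfrac1L)+o(1).
$$
Letting $n\to\infty$ and then $L\to\infty$ completes the proof.
\end{proof}

\subsection{Lower bounds}

For any graded quotient $A$ of $S$ and $f\in S_d$, we have $\dim(A/fA)_k\ge\dim A_k-\dim A_{k-d}$. Multiplying by $t^k$, summing, and iterating over the $r$ forms gives
\begin{equation}\label{eq:lower}
\sum_{k\ge0}h_kt^k\ge\frac{(1-t^d)^r}{(1-t)^n}\qquad\text{for }0<t<1.
\end{equation}
Our upper bounds leave only one way for this inequality to hold.

\begin{proof}[Proof of Theorems \ref{thm:reg} and \ref{thm:hilb}]
Fix $\delta'\in(0,\delta_*)$ and let $t=u(\delta')$. By \eqref{eq:s}, the function $y\mapsto s(y)+y\log t$ is strictly increasing on $[0,\delta']$ and strictly decreasing on $[\delta',\infty)$. Its maximum is
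$$
\alpha\log(1-t^d)-\log(1-t),
$$
which is exactly the exponential rate of the right-hand side of \eqref{eq:lower}.

By Lemma \ref{lem:vanish}, the sum in \eqref{eq:lower} has $O(n)$ nonzero terms. Let $k_n$ be the index of a largest one. Comparing \eqref{eq:lower} with Lemma \ref{lem:upper} shows that
\begin{equation}\label{eq:kn}
k_n/n\to\delta',\qquad h_{k_n}\ge e^{ns(\delta')-o(n)}.
\end{equation}
In particular, $\dreg(n,r)>k_n$. As $\delta'<\delta_*$ is arbitrary, this and Lemma \ref{lem:vanish} prove Theorem \ref{thm:reg}.

Now let $D/n\to\delta\in(0,\delta_*)$, and take $\delta'\in(\delta,\delta_*)$. By \eqref{eq:crude} and \eqref{eq:kn},
$$
\frac1n\log h_D\ge s(\delta')-(\delta'-\delta)\log\Big(1+\frac1\delta\Big)-o(1).
$$
Letting $\delta'\downarrow\delta$ gives the lower bound in Theorem \ref{thm:hilb}. The upper bound is Lemma \ref{lem:upper}.
\end{proof}

\section{Discussion and further questions}\label{sec:disc}

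\subsection{Fr\"oberg's conjecture}

We have not proved \eqref{eq:froberg} itself. Theorem \ref{thm:hilb} is compatible with unexpected relations that change the Hilbert function by a subexponential factor. Nor does Theorem \ref{thm:reg} capture the correction of order $n^{1/3}$ that is predicted in \cite{BFSY05}. Our argument lets $N$, $p$ and $l$ tend to infinity in turn, and gives no useful rate.

\subsection{Positive characteristic}

The condition $h_D(n,r)=0$ says that a certain polynomial with integer coefficients is nonzero. For each $n$, our upper bound therefore holds over infinite fields of all but finitely many characteristics. Small characteristic, which is the case of most interest in cryptography, is not covered. Both the inner product in Section \ref{sec:free} and the spanning property in Lemma \ref{lem:generic} rely on characteristic zero.

\subsection{Gaussian systems}

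Proposition \ref{prop:tree} is a metric statement about the model \eqref{eq:model}, and semicontinuity transfers only its algebraic consequences. It is natural to ask whether the operator $\sum_af_af_a^*$ for dense Gaussian forms is itself governed by the same Dyson equation, and whether it has a spectral gap above zero in degrees below $\delta_*n$. This would be the analytic counterpart, for polynomial systems, of the intrinsic freeness of \cite{BBvH23}.

\end{document}
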